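\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}

\title[Weyl's theorem on quadrics]{On systems comprising a quadratic form and polynomials modulo one: Weyl's theorem on quadrics in three or more variables}
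\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Weyl's equidistribution theorem, for polynomials of every degree, on the primitive integer points of ellipsoids in at least $4$ variables. We also prove it on the spheres $x_1^2+x_2^2+x_3^2=N$, under two splitting conditions and in the absence of a Siegel zero, and we obtain the corresponding extension of the Oppenheim conjecture. The proofs use dynamics on spaces of affine lattices and, for three squares, a sieve.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the joint values at integer points of a quadratic form and of arbitrary real polynomials, the latter taken modulo $1$. Each part of this system is well understood by itself. By Weyl's theorem, a polynomial with an irrational nonconstant coefficient is equidistributed modulo $1$. By Margulis' solution \cite{Ma89} of the Oppenheim conjecture, an irrational, indefinite, nondegenerate quadratic form in $n\geq3$ variables has dense values. See \cite{MaMo} for inhomogeneous forms and \cite{LMWY} for a polynomial rate. We ask whether Weyl's theorem survives when the value of the quadratic form is prescribed.

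\subsection*{Systems of forms}
Dani and Margulis \cite{DM90} proved density for a ternary quadratic form together with a linear form whose kernel is tangent to its cone. Bandi and Ghosh \cite{BG} allowed the quadratic form to be inhomogeneous, and raised the problem of more general inhomogeneous systems. Gorodnik \cite{Gor} and Sargent \cite{Sar} combined a quadratic form with linear forms in higher dimensions. General systems are studied by the circle method, which needs many variables; see \cite{KY} for recent work on quadratic systems.

\subsection*{Integer points on ellipsoids}
For a positive definite integral quadratic form $Q$ in $n$ variables, put
$$E_N=\{x\in\ZZ^n \text{ primitive}\;:\;Q(x)=N\}.$$
The directions $x/\sqrt N$ equidistribute. For three squares this is due to Linnik under a splitting condition, and to Duke \cite{Duke} without it. The distribution of $f(x)$ modulo $1$ is a finer question, since $f$ oscillates at the scale of the lattice.

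For linear $f$ it is answered by the circle method when $n\geq5$, and by Kloosterman's refinement when $n=4$; see Magyar \cite{Mag02,Mag07}. When $n=3$, Kloosterman's method bounds the exponential sum only by about $\sqrt N$, which is also the number of terms. For nonlinear $f$, Weyl differencing needs a number of variables that grows with the degree. We know of no earlier result for an irrational linear form on the sphere in $3$ variables, or for all degrees in a fixed number of variables.

\subsection*{Results}
Let $P_d$ be the Legendre polynomial of degree $d$. Every odd prime is called \emph{$1$-good}. For $k\geq2$, a prime $p\equiv1\pmod 4$ is \emph{$k$-good} if $P_d$ has a root in $\ZZ_p$ for every even $d$ with $2\le d\leq k$. There are infinitely many such primes. Let $\cN_k(B)$ be the set of squarefree $N>1$, $N\not\equiv7\pmod8$, such that for $\chi_N=\left(\frac{-4N}{\cdot}\right)$:
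\begin{enumerate}
\item[(i)] $\chi_N(p_1)=\chi_N(p_2)=1$ for two distinct odd primes $p_1,p_2\leq B$, of which $p_1$ is $k$-good;
\item[(ii)] $L(s,\chi_N)\neq0$ for $1-1/(B\log N)\leq s\leq1$.
\end{enumerate}
We write $e(t)=e^{2\pi it}$. The main result describes all polynomials that fail to oscillate on $E_N$.

\begin{theorem}\label{thm:main}
Let $Q$ be a positive definite integral quadratic form in $n$ variables, let $F$ be a continuous function on $\{Q=1\}$, and let $k\geq1$, $\delta>0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $n\geq4$ and $E_N\neq\emptyset$;
\item[(b)] $Q=x_1^2+x_2^2+x_3^2$ and $N\in\cN_k(B)$.
\end{enumerate}
There is a constant $C$, depending only on $Q,F,k,\delta$, and on $B$ in case (b), with the following property. If $f$ is a real polynomial of degree at most $k$ and
\begin{equation}\label{eq:large}
\Big|\frac1{|E_N|}\sum_{x\in E_N}F(x/\sqrt N)\,e(f(x))\Big|\geq\delta,
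\end{equation}
then on the real ellipsoid $\{Q=N\}$ we have
\begin{equation}\label{eq:dec}
f(x)=c+\frac{f_1(x)}q+f_2(x/\sqrt N).
\end{equation}
Here $c\in\RR$, $q\leq C$ is a positive integer, $f_1,f_2$ have degree at most $k$, $f_1$ has integer coefficients, and the coefficients of $f_2$ are at most $C$ in absolute value.
\end{theorem}

\begin{corollary}\label{cor:weyl}
Let $f$ be a real polynomial of degree $k\geq1$ whose leading form is not congruent modulo $Q$ to a form with rational coefficients. As $N\to\infty$ subject to (a), or to (b) with $B$ fixed, the average in \eqref{eq:large} tends to $0$ for every $F$, and $(f(x))_{x\in E_N}$ becomes equidistributed modulo $1$.
\end{corollary}

\begin{corollary}\label{cor:three}
Fix $B$.
\begin{enumerate}
\item Let $\alpha_1,\alpha_2,\alpha_3>1$ be irrational. Every large $N\in\cN_1(B)$ equals $\lfloor\alpha_1a_1\rfloor^2+\lfloor\alpha_2a_2\rfloor^2+\lfloor\alpha_3a_3\rfloor^2$ for some positive integers $a_i$.
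\item Let $A\subset\ZZ^3$ have positive upper Banach density. There is an integer $q\geq1$ such that $A$ contains two points at distance $q\sqrt N$ for every large $N\in\cN_1(B)$.
\end{enumerate}
\end{corollary}

\noindent\textbf{Remarks}:
\begin{enumerate}
\item Corollary \ref{cor:weyl} applies, for instance, to $\alpha x_1^k$ for every irrational $\alpha$, with no Diophantine condition. For statements like Corollary \ref{cor:three} in five or more variables, see \cite{BGV} and \cite{Mag08}.
\item As $B\to\infty$, the density of $\cN_k(B)$ among the squarefree $N\not\equiv7\pmod 8$ tends to $1$. For large $B$, condition (ii) excludes only $O(\log\log T)$ values of $N\leq T$, by Landau's theorem \cite[\S11.2]{MV}. We have not been able to remove (i) and (ii), and our proof gives no rate.
\item The use of $p$-adic dynamics for definite forms goes back to Linnik, and we follow Ellenberg and Venkatesh \cite{EV} and Aka, Einsiedler and Shapira \cite{AES}. We encode the polynomial as a large real translation that commutes with the stabilizer of an integer point. Case (a) then uses the linearization method of \cite{DM93,MS}. Case (b) uses a theorem of Einsiedler and Lindenstrauss \cite{EL}. The idea of excluding its exceptional measures by a sieve, under a hypothesis like (ii), is due to Khayutin \cite{Kh1}, who treated torsion points in a torus bundle in \cite{Kh2}. Here the sieve is applied to a single coordinate of $x$.
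\end{enumerate}

For indefinite forms, real unipotent flows are available and the argument is much shorter. Put $Q_\xi(x)=Q(x+\xi)$.

\begin{theorem}\label{thm:opp}
Let $Q$ be a real, indefinite, nondegenerate quadratic form in $n\geq3$ variables, and let $\xi\in\RR^n$. Let $\Phi:\RR^n\to\RR^s$ be either $Q_\xi$, or the pair $(Q_\xi,L)$, where $n=3$ and $L$ is a linear form whose kernel is tangent to $\{Q=0\}$. Let $f_1,\dots,f_m$ be real polynomials. Then
$$\{(\Phi(x),f_1(x),\dots,f_m(x))\;:\;x\in\ZZ^n\}$$
is dense in $\RR^s\times(\RR/\ZZ)^m$ if and only if $\RR[\Phi]\cap\QQ[x]=\QQ$ and no nontrivial integer combination of the $f_i$ lies in $\RR[\Phi]+\QQ[x]$.
\end{theorem}

The case $m=0$ is the subject of \cite{Ma89,DM90,MaMo,BG}, and we do not claim it as new.

\section{Notation}\label{sec:not}
The letters $\ell,p$ denote primes, and $\|t\|$ is the distance from $t$ to $\ZZ$. Let $\chi_4$ be the nontrivial character modulo $4$ and let $r=1*\chi_4$, so that $4r$ counts representations as a sum of two squares. Except in Section \ref{sec:opp}, $Q$ is as in Theorem \ref{thm:main}, $\bG=\SO(Q)$, and $\bG_x$ is the stabilizer of $x$.

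For $d\geq1$, let $\cH_d$ be the space of $Q$-harmonic forms of degree $d$ and $W_d$ its dual. Let $W_d(\ZZ)$ be the lattice dual to $\cH_d\cap\ZZ[x]$, and let $Z_d(x)\in W_d$ be evaluation at $x$. Thus $Z_d(gx)=gZ_d(x)$. We use the following standard facts.
\begin{itemize}
\item The $W_d$ are absolutely irreducible, pairwise nonisomorphic representations of $\bG$ over $\QQ$. If $Q(x)\neq0$, the vectors fixed by $\bG_x$ are the multiples of $Z_d(x)$.
\item On $\{Q=N\}$, a polynomial of degree at most $k$ agrees with an element of $\RR\oplus\cH_1\oplus\dots\oplus\cH_k$.
\item Over $\CC$, the space $\cH_d$ is spanned by the forms $\langle a,x\rangle_Q^d$ with $Q(a)=0$. So $\Lie\bG$ acts faithfully on $W_d$, and $Z_d$ vanishes only at $0$. By the Nullstellensatz, the content of $Z_d(x)$ is bounded for primitive $x\in\ZZ^n$.
\end{itemize}

From now on $N$ runs through an increasing sequence satisfying (a) or (b). We pass to subsequences freely.

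\begin{definition}
A real sequence $\theta=(\theta_N)$ is \emph{$d$-minor} if $N^{d/2}\|q\theta_N\|\to\infty$ for every integer $q\geq1$. Sequences $\theta_1,\dots,\theta_m$, with assigned degrees $d_j\in\{1,\dots,k\}$, form an \emph{independent family} if $m\geq1$ and, for each $d$, every nontrivial integer combination of the $\theta_j$ with $d_j=d$ is $d$-minor.
\end{definition}

A nonzero rational multiple of a $d$-minor sequence is $d$-minor.

We choose a set of places $S$ and vectors $v_p$ with $Q(v_p)=N$ as follows. Put $v_\infty=\sqrt N\,v_0$, where $v_0$ is fixed and $Q(v_0)=1$.
\begin{itemize}
\item In case (a), $S=\{\infty,p\}$, where $p$ is an odd prime at which $Q$ is unimodular and has Witt index at least $2$. We take $v_p\in E_N$.
\item In case (b), we may assume that the primes in (i) do not depend on $N$, and $S=\{\infty,p_1,p_2\}$. As $-N$ is the square of a unit in $\ZZ_{p_i}$, we can take $v_{p_i}$ to be a unit multiple of a fixed primitive vector.
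\end{itemize}
In both cases we may assume that $v_p\to v_p^*$ for each finite $p\in S$.

Let $\QQ_S$ be the product of the completions at $S$, and embed the $S$-integers $\ZZ_S$ diagonally. A subscript $S$ on a group denotes its $\QQ_S$-points. Let $H_N\subset G_S$ be the stabilizer of $v=(v_p)_{p\in S}$, and let $K=\bG(\RR)\times\prod_{p\in S\setminus\{\infty\}}\bG(\ZZ_p)$.

Fix an independent family, an integer $q'\geq3$ prime to the primes in $S$, and a class $a\in(\ZZ/q')^n$. Let $\Gamma\subset\bG(\ZZ_S)$ be the principal congruence subgroup of level $q'$, and put
\begin{gather*}
W=\bigoplus_{j=1}^mW_{d_j},\qquad \bP=W\rtimes\bG,\qquad\Lambda=W(\ZZ_S)\rtimes\Gamma,\\
X=\Gamma\backslash G_S,\qquad Y=\Lambda\backslash P_S.
\end{gather*}
Both spaces are compact, and $Y$ is a space of affine lattices in $W_S$. Since $\Gamma\cap K$ is trivial, we regard $K$ as a compact open subset of $X$.

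Normalize the Haar measure of $H_N$ so that $H_N\cap K$ has mass $1/|E_N|$. For each $x\in\ZZ_S^n$ which is primitive over $\ZZ_S$, with $Q(x)=N$ and $x\equiv a\pmod{q'}$, translate this measure to the coset $\{g\in G_S:gv=x\}$. The sum over $x$ is left $\Gamma$-invariant, and defines an $H_N$-invariant measure $\mu_N$ on $X$. Finally, put
$$w(x)=(\theta_jZ_{d_j}(x))_j\in W(\RR)\subset W_S,$$
with zero components at the finite places. Let $\nu_N$ be the image of $\mu_N$ under $\Gamma g\mapsto\Lambda g\,w(v_\infty)$. It is $H_N$-invariant, because $w(v_\infty)$ commutes with $H_N$. If $gv=x$, then $g\,w(v_\infty)=w(x)\,g$ in $P_S$.

\section{Preparatory Lemmata}

\begin{lemma}\label{l:mass}
We have $|E_N|\to\infty$ and $\nu_N(Y)\ll1$. If $\Psi$ is a function on $Y$ supported over $K$, then
\begin{equation}\label{eq:unfold}
\int\Psi\,d\nu_N=\frac1{|E_N|}\sum_{x\in E_N,\ x\equiv a\,(q')}\ \int_{\{g\in K:\,gv=x\}}\Psi(\Lambda w(x)g)\,dg,
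\end{equation}
where $dg$ is the invariant probability measure.
\end{lemma}
\begin{proof}
By Witt's theorem for unimodular $\ZZ_p$-lattices, $\bG(\ZZ_p)$ is transitive on the primitive vectors of norm $N$. This gives \eqref{eq:unfold}.

Write $G_S$ as a finite union of sets $\Gamma g_iK$. The vectors $x$ that occur over $g_iK$ are primitive vectors of norm $N$ in a fixed lattice in the genus of $\ZZ^n$, and each contributes mass at most $1/|E_N|$. For three squares the genus has one class, and $|E_N|\to\infty$ by Siegel's theorem. For $n\geq4$, the representation numbers of every lattice in the genus have the same main term, with error $O(N^{(n-1)/4+\varepsilon})$ \cite[Chapter 11]{Iw}. By M\"obius inversion the same holds for primitive representations. Their main term is $\gg N^{n/2-1-\varepsilon}$, since $E_N\neq\emptyset$. Both claims follow.
\end{proof}

\begin{lemma}\label{l:red}
Suppose that, for all choices made in Section \ref{sec:not}, every weak limit $\nu$ of the $\nu_N$ is $W_S$-invariant. Then Theorem \ref{thm:main} holds.
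\end{lemma}
\begin{proof}
If the theorem fails, there is a sequence of pairs $(N,f)$ satisfying \eqref{eq:large}, such that \eqref{eq:dec} holds with bounded $C$ along no subsequence. Necessarily $N\to\infty$, since for bounded $N$ we may reduce the coefficients of $f$ modulo $1$.

On $\{Q=N\}$ write $f=c+\sum_j\theta_jh_j$, with fixed linearly independent rational forms $h_j\in\cH_{d_j}$. Suppose that a nontrivial integer combination of the $\theta_j$ of degree $d$ is not $d$-minor. Along a subsequence it equals a rational number with fixed denominator plus $O(N^{-d/2})$, and we use this relation to eliminate one $\theta_j$. After finitely many steps and a rescaling,
$$f(x)=c+\frac{f_1(x)}q+f_2(x/\sqrt N)+\sum_{j=1}^m\theta_jh_j(x).$$
Here $q$ is fixed, $f_1\in\ZZ[x]$, $f_2$ has bounded coefficients, and the $h_j$ are fixed nonzero integral harmonic forms. Our assumption forces $m\geq1$, so the $\theta_j$ form an independent family. We may assume that $f_1$ is constant modulo $q$, and that $f_2$ converges to some $f_2^*$.

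Take $q'$ divisible by the part of $q$ prime to $S$, and fix a class $a$ modulo $q'$. On this class, $e(f_1(x)/q)$ extends to a locally constant function $\psi$ on $\prod_p\ZZ_p^n$, where $p$ runs over the primes in $S$. With $h=(h_j)_j$ and $\{\cdot\}_p$ the $p$-adic fractional part,
$$\lambda(w)=e\Big(\langle h,w_\infty\rangle-\sum_p\{\langle h,w_p\rangle\}_p\Big)$$
is a nontrivial character of $W_S/W(\ZZ_S)$. Define a continuous function on $Y$, supported over $K$, by
$$\Psi(\Lambda wg)=\lambda(w)\,F(g_\infty v_0)\,e(f_2^*(g_\infty v_0))\,\psi((g_pv_p^*)_p)\qquad(g\in K).$$
Its integral against any $W_S$-invariant measure is zero, so $\int\Psi\,d\nu_N\to0$. Summing \eqref{eq:unfold} over $a$ contradicts \eqref{eq:large}.
\end{proof}

Given $d$ and integers $c_j$, indexed by the $j$ with $d_j=d$ and not all zero, we call $\pi(w)=\sum c_jw_j$ a \emph{projection} $W\to W_d$. It extends to a homomorphism $\bP\to W_d\rtimes\bG$. Note that
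\begin{equation}\label{eq:proj}
\pi(w(x))=\theta Z_d(x),\quad\text{where }\theta=\sum c_j\theta_j\text{ is $d$-minor}.
\end{equation}

\begin{lemma}\label{l:levi}
Let $\bL\subset\bP$ be a $\QQ$-subgroup that maps onto $\bG$ and does not contain $W$. Then $\pi(\bL)=w_0\bG w_0^{-1}$ for some projection $\pi:W\to W_d$ and some $w_0\in W_d(\ZZ)$.
\end{lemma}
\begin{proof}
The group $\bL\cap W$ is a proper rational $\bG$-submodule of $W$. By Schur's lemma it lies in the kernel of a projection $\pi$. Then $\pi(\bL)$ is a Levi subgroup of $W_d\rtimes\bG$ defined over $\QQ$, so it is conjugate to $\bG$ by some $w_0\in W_d(\QQ)$. Multiplying $\pi$ by an integer makes $w_0$ integral.
\end{proof}

The remaining two lemmata are needed only for three squares. The first is a form of the argument of Erd\H os \cite{Er} and Shiu \cite{Shiu}.

\begin{lemma}\label{l:sieve}
Let $0<\eta<1$ and let $R$ be large. Let $g$ be multiplicative, with $g(2^i)=0$ and $0\leq g(\ell^i)\leq2\ell^{-i}$ for $i\geq1$. Let $\mathbf n$ be a random integer in $[1,R^2]$ such that $|\Pr(D\mid\mathbf n)-g(D)|\leq R^{-\eta}$ for all $D\leq R^\eta$. Then
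$$\mathbb E\,r(\mathbf n)\ll_\eta\exp\Big(\sum_{\ell\leq R}\chi_4(\ell)g(\ell)\Big).$$
\end{lemma}
\begin{proof}
Put $Z=R^{\eta/4}$. List the prime powers exactly dividing $\mathbf n$ in increasing order of the primes. Let $b$ be the longest initial product that is at most $Z$, and write $\mathbf n=bc$.

The claimed bound is $\gg(\log R)^{-2}$, while $r(\mathbf n)\leq R^{o(1)}$. So we may discard the following two events.
\begin{itemize}
\item $\mathbf n$ is divisible by some $\ell^i>Z^{1/2}$ with $\ell\leq Z^{1/2}$. The least such power has $i\geq2$ and $\ell^i\leq Z$, so the probability is $\ll Z^{-1/4}$.
\item $b>Z^{1/2}$ and $b$ has no prime factor above $\log R$. There are $R^{o(1)}$ such $b$, so the probability is at most $Z^{-1/2+o(1)}$.
\end{itemize}

Let $s\geq1$ be least such that $c$ has no prime factor up to $y_s=Z^{1/(s+1)}$. Then $r(c)\leq C_1^s$ with $C_1=C_1(\eta)$. If $s\geq2$, then $b>Z^{1/2}$, all prime factors of $b$ are below $Z^{1/s}$, and $Z^{1/s}>\log R$. In particular $C_1^s=R^{o(1)}$. By Selberg's sieve, a given pair $(b,s)$ has probability
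$$\ll g(b)\prod_{\ell\leq y_s,\ \ell\nmid b}(1-g(\ell))+Z^{1+o(1)}R^{-\eta}.$$
The second term contributes $R^{-\eta/2+o(1)}$ in total. Put $g^*(b)=r(b)g(b)\prod_{\ell\mid b}(1-g(\ell))^{-1}$. For each $s$, the first term contributes
$$\ll_\eta C_1^ss^2\exp\Big(-\sum_{\ell\leq R}g(\ell)\Big)\sum_bg^*(b).$$

For $s=1$ the last sum is $\ll\exp(\sum_{\ell\leq R}r(\ell)g(\ell))$. For $s\geq2$, fix $A$ with $e^{A/2}>2C_1$ and put $\kappa=As/\log Z$, which is at most $1/4$ for large $R$. Since $\sum_{\ell\leq Z^{1/s}}(\ell^\kappa-1)/\ell\ll_A1$, we get
$$\sum_bg^*(b)\leq Z^{-\kappa/2}\prod_{\ell\leq Z^{1/s}}\sum_{i\geq0}g^*(\ell^i)\ell^{i\kappa}\ll_Ae^{-As/2}\exp\Big(\sum_{\ell\leq R}r(\ell)g(\ell)\Big).$$
Now sum over $s$ and use $r(\ell)-1=\chi_4(\ell)$.
\end{proof}

\begin{lemma}\label{l:nonconc}
Assume case (b). Fix $0<\varepsilon<1/2$, a power $M>1$ of an odd prime $p$, and an integer $t$ with $p\nmid N-t^2$ for all large $N$. Let $\varphi(u)=\sum_{i=0}^d\alpha_iu^i$ be real polynomials, depending on $N$, such that $\alpha_d$ is $d$-minor. Then
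$$\limsup_{N\to\infty}\frac{|\{x\in E_N:\ x_1\equiv t\ (M),\ \|\varphi(x_1)\|\leq\varepsilon\}|}{|E_N|}\ll_{d,B}\frac\varepsilon M.$$
\end{lemma}
\begin{proof}
Put $R=\sqrt N$ and $\mathfrak S=\exp(\sum_{\ell\leq R}\chi_N(\ell)/\ell)$. By (ii) and \cite[Theorem 11.4]{MV}, we have $(L'/L)(s,\chi_N)\ll_B\log N$ for $1\leq s\leq1+1/\log N$. Hence $L(1,\chi_N)\asymp_BL(1+1/\log N,\chi_N)\asymp\mathfrak S$. The formulas of Gauss and Dirichlet then give
\begin{equation}\label{eq:gauss}
|E_N|\gg_BR\,\mathfrak S.
\end{equation}

Let $\psi\geq0$ be a trigonometric polynomial with $\psi\geq1$ on $[-\varepsilon,\varepsilon]$ and mean $\hat\psi(0)\asymp\varepsilon$. Call $N$ \emph{major} if some positive integer $q\leq R^{1/100}$ satisfies $\|q\alpha_i\|\leq R^{1/100-i}$ for $1\leq i\leq d$. Otherwise put $q=1$.

Below, $u$ runs over the integers with $|u|<R$ and $u\equiv t\pmod M$. Write $N-u^2=n'_un_u$, where $n_u$ is the largest divisor prime to $2pq$, and put $a_u=r(n'_u)\psi(\varphi(u))$. The number of points to be counted is at most $4\sum_ua_ur(n_u)$.

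Let $\varrho(D)$ be the number of square roots of $N$ modulo $D$. As $N$ is squarefree, $\varrho(\ell^i)\leq2$ for odd $\ell$. Put $g(D)=\varrho(D)/D$ if $(D,2pq)=1$, and $g(D)=0$ otherwise. Also put
$$\sigma_0=\frac1M\prod_{\ell\mid q,\ \ell\nmid2p}m_\ell,\qquad m_\ell=\sum_{i\geq0}\frac{\chi_4(\ell^i)\varrho(\ell^i)}{\ell^i}\geq\frac13.$$
We claim that, for some $\eta=\eta(d)>0$ and all $D\leq R^{\eta}$,
\begin{equation}\label{eq:level}
\sum_{u:\,D\mid n_u}a_u=g(D)\sum_ua_u+O(R^{1-2\eta}),\qquad\sum_ua_u=(2\hat\psi(0)+o(1))R\sigma_0.
\end{equation}
In \eqref{eq:level} and its proof, constants may depend on $M$ and $\psi$. We may assume $(D,2pq)=1$.

\medskip\noindent Case 1: $N$ is not major.

Here $r(n'_u)=1$. We use Weyl's inequality in the following form \cite[Proposition 4.3]{GT}. If the exponential sum over $(-R,R)$ of a polynomial of degree $d$ has size at least $\rho R$, with $\rho<1/2$, then its coefficients $\beta_i$, $i\geq1$, satisfy $\|q_1\beta_i\|\leq\rho^{-O_d(1)}R^{-i}$ for some positive integer $q_1\leq\rho^{-O_d(1)}$.

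Detect a residue class modulo $DM$ by additive characters. If $\eta$ is small and $h\neq0$ is fixed, the sum of $e(h\varphi(u))$ over the class is $O(R^{1-3\eta})$, for otherwise $N$ would be major. Summing over the $\varrho(D)$ relevant classes gives \eqref{eq:level}.

\medskip\noindent Case 2: $N$ is major.

Write $\varphi=\varphi_1/q+\varphi_2$, where $\varphi_1\in\ZZ[u]$ and $\varphi_2$ has total variation $O(R^{1/100})$ on $[-R,R]$. Expand $r(n'_u)=\sum\chi_4(b)$, the sum being over $b\mid N-u^2$ composed of primes dividing $2pq$. Only $R^{o(1)}$ integers $b\leq N$ are composed of these primes. So the terms with $b>R^{1/4}$ contribute $O(R^{3/4+o(1)})$. For the other terms, split $u$ into classes modulo $MqbD$ and compare each sum with an integral. By the Chinese remainder theorem, for fixed $h$,
$$\sum_{u:\,D\mid n_u}r(n'_u)e(h\varphi(u))=g(D)\,\sigma_h\int_{-R}^Re(h\varphi_2(u))\,du+O(R^{4/5}).$$
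Here $\sigma_h$ is the product over $\ell\mid2pq$ of the integrals
$$\int r\big(\ell^{\operatorname{ord}_\ell(N-u^2)}\big)\,e(\{h\varphi_1(u)/q\}_\ell)\,du,$$
taken over $\ZZ_\ell$ if $\ell\neq p$ and over $t+M\ZZ_p$ if $\ell=p$. For $h=0$ this agrees with $\sigma_0$ above. The first part of \eqref{eq:level} follows.

Let $h\neq0$, let $q_h$ be the reduced denominator of the coefficient of $u^d$ in $h\varphi_1/q$, and let $j=\operatorname{ord}_\ell q_h$. By Hua's bound for complete sums \cite[Theorem 7.1]{Vau}, the integral of $e(\{h\varphi_1/q\}_\ell)$ over a coset of $\ell^i\ZZ_\ell$ is
$$\ll_d\ell^{-i}\min(1,\ell^{-(j-id)/(2d)})\leq\ell^{-i/2}\ell^{-j/(2d)}.$$
So the factor of $\sigma_h$ at $\ell$ is $\ll_d\ell^{-j/(2d)}$. It is also bounded by the corresponding factor of $\sigma_0$. Hence $\sigma_h\ll q_h^{-1/(3d)}\sigma_0$. If $\beta$ is the coefficient of $u^d$ in $\varphi_2$, van der Corput's lemma bounds the real integral by $O(R(1+|\beta|R^d)^{-1/d})$. Since $\alpha_d$ is $d$-minor, $q_h+|\beta|R^d\to\infty$. As $\sigma_0\geq R^{-o(1)}$, the second part of \eqref{eq:level} follows.

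\medskip
By \eqref{eq:level}, Lemma \ref{l:sieve} applies for large $N$ to $n_u$, chosen with probability proportional to $a_u$. For odd $\ell$ we have $\chi_4(\ell)\varrho(\ell)=\chi_4(\ell)+\chi_N(\ell)$ and $m_\ell=1+\chi_4(\ell)\varrho(\ell)/\ell+O(\ell^{-2})$. Therefore
$$\sum_ua_ur(n_u)\ll_d\varepsilon R\sigma_0\exp\Big(\sum_{\ell\leq R}\chi_4(\ell)g(\ell)\Big)\ll\frac\varepsilon MR\,\mathfrak S,$$
with constants independent of $M$ and $\varepsilon$. Now use \eqref{eq:gauss}.
\end{proof}

\section{Proof of Theorem \ref{thm:opp}}\label{sec:opp}
We prove a statement that covers every system with enough unipotent symmetry.

\begin{proposition}\label{p:gen}
Let $H$ be a group of affine transformations of $\RR^n$ generated by unipotent one-parameter subgroups, and let $\cA=\RR[x]^H$. Let $f=(f_1,\dots,f_m)$ be a real polynomial map. Suppose that $\cA\cap\QQ[x]=\QQ$, and that no nontrivial integer combination of the $f_i$ lies in $\cA+\QQ[x]$. Then $\{(hx,f(x)):h\in H,\ x\in\ZZ^n\}$ is dense in $\RR^n\times(\RR/\ZZ)^m$.
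\end{proposition}
\begin{proof}
Consider the $\QQ$-group of maps $(x,y)\mapsto(gx+b,\,y+\phi(x))$ of affine $(n+m)$-space, where $g\in\SL_n$ and $\phi$ is a polynomial map of degree at most $\deg f$. Its integer points form a lattice $\Delta$ which preserves $\ZZ^{n+m}$. Let $H$ act trivially on $y$, put $\tau(x,y)=(x,y+f(x))$, and let $\widetilde H=\tau H\tau^{-1}$.

By Ratner's orbit closure theorem \cite{Ra91} and \cite[Proposition 3.2]{Shah}, the closure of $\widetilde H\Delta$ is $\bL(\RR)^\circ\Delta$, where $\bL$ is the smallest $\QQ$-subgroup containing $\widetilde H$. This group is generated by the $\operatorname{Aut}(\CC)$-conjugates of unipotent subgroups. So it is connected and has no nontrivial characters.

We claim that $\bL$ has no nonconstant invariant polynomial. If it has one, then it has one, say $I(x,y)$, with rational coefficients. Being $\widetilde H$-invariant, $I$ lies in $\cA[y-f(x)]$. By the first hypothesis it involves $y$. Its derivatives in $y$ are again rational and invariant, so we may assume that
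$$I=a_0(x)+\sum_{i=1}^ma_i(x)(y_i-f_i(x)),\qquad a_i\in\cA,$$
with $a_1,\dots,a_m$ not all zero. These $m$ coefficients lie in $\cA\cap\QQ[x]=\QQ$. Then $\sum a_if_i=a_0-I(x,0)$, contrary to the second hypothesis.

In the absence of characters, every semi-invariant polynomial is invariant. So $\bL$ has no nonconstant invariant rational function and no invariant hypersurface. By Rosenlicht's theorem it has a Zariski open orbit $\mathcal U$, and the complement of $\mathcal U$ has codimension at least $2$. Thus $\mathcal U(\RR)$ is connected and dense. The orbits of $\bL(\RR)^\circ$ in it are open, so it is a single orbit, and it contains an integer point.

It follows that $\widetilde H\ZZ^{n+m}=\widetilde H\Delta\ZZ^{n+m}$ is dense. Applying $\tau^{-1}$, the points $(hx,y-f(x))$, with $h\in H$ and $(x,y)\in\ZZ^{n+m}$, are dense in $\RR^{n+m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opp}]
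Use $x+\xi$ as coordinates. If $\Phi=Q_\xi$, take $H=\SO(Q)^\circ$, whose ring of invariants is $\RR[Q_\xi]$. In the tangent case, a linear change of variables makes $Q$ and $L$ proportional to $2x_1x_3-x_2^2$ and $x_3$. Take for $H$ the flow of $x_2\partial_1+x_3\partial_2$, whose invariants are generated by these two forms. In both cases $\cA=\RR[\Phi]$ and $\Phi(\RR^n)$ is dense in $\RR^s$, so the Proposition gives density.

Conversely, suppose that one of the two conditions fails. Clearing denominators, we find a polynomial $I$ on $\RR^s$ and $c\in\ZZ^m$ with $I(\Phi(x))+c\cdot f(x)\in\ZZ$ for all $x\in\ZZ^n$, where $c\neq0$ or $I$ is nonconstant. This confines the values to a proper closed set.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Let $\nu_N\to\nu\neq0$. By Lemma \ref{l:red}, we must show that $\nu$ is $W_S$-invariant.

Call a probability measure on $Y$ \emph{algebraic with group $\bL$} if it is the invariant measure on a closed orbit $\Lambda L'b$. Here $b\in P_S$, $\bL\subset\bP$ is a $\QQ$-subgroup, and $L'$ has finite index in $L_S$. If $W\subset\bL$, such a measure is $W_S$-invariant, since $W_S$ is normal and divisible.

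\subsection*{Four or more variables}
We use the theorem of Ratner \cite{Ra95} and Margulis and Tomanov \cite{MT}, in the arithmetic form of \cite[Theorem 2]{Tom}. It says that a probability measure on $Y$, invariant and ergodic under a unipotent one-parameter subgroup $U$, is algebraic, with $\bL$ connected and $bUb^{-1}\subset L'$.

\begin{proof}[Proof in case (a)]
By the choice of $p$, the space $v_p^\perp\subset\QQ_p^n$ contains a nonzero isotropic vector $a_1$. It also contains an anisotropic vector $a_2\perp a_1$. Let $u_N$ be a multiple of norm $1$ of the map $y\mapsto\langle y,a_1\rangle_Qa_2-\langle y,a_2\rangle_Qa_1$. This is a nilpotent element of $\mathfrak h_N=\mathfrak{so}(v_p^\perp)$. It lies in no proper ideal: either $\mathfrak h_N$ is absolutely simple, or $n=5$ and we use $u_N^2\neq0$.

We may assume $u_N\to u\neq0$. Then $\nu$ is invariant under $U=\exp(\QQ_pu)$. For a connected $\QQ$-subgroup $\bL\subset\bP$, put
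$$Y(\bL)=\{\Lambda b:\ b\in P_S,\ \Ad(b_p)u\in\Lie\bL(\QQ_p)\}.$$
There are countably many $\bL$. By the classification, it suffices to show that $\nu(Y(\bL))=0$ whenever $W\not\subset\bL$. Suppose not, and take a counterexample $\bL$ of least dimension.

\medskip\noindent Step 1: Linearization.

Let $V=\bigwedge^{\dim\bL}\Lie\bP$, and let $z_{\bL}\in V(\QQ)$ represent $\Lie\bL$. The set $\cV=\Lambda z_{\bL}$ is discrete and closed in $V_S$. Define Radon measures on $V_S$ by
$$\omega_N(A)=\int|b^{-1}\cV\cap A|\,d\nu_N(\Lambda b),$$
and define $\omega$ from $\nu$ in the same way. Then $\omega_N$ is $H_N$-invariant, and $\omega_N\to\omega$ vaguely.

Let $V_u=\{z\in V_S:z_p\wedge u=0\}$. For $\nu$-almost every $\Lambda b$, the set $b^{-1}\cV\cap V_u$ has at most two elements. Indeed, two elements coming from different conjugates of $\bL$ would place $\Lambda b$ in $Y(\bL_0)$, where $\bL_0$ is the identity component of their intersection. This set is null by minimality. Two elements coming from the same conjugate differ by a sign, because all eigenvalues of elements of $\bP(\RR)$ on $V$ have modulus $1$. Hence
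$$0<\omega(V_u)\leq2\nu(Y).$$

Fix a power $C_0$ of $p$ such that $V_u\cap\{|z_\infty|<C_0,\ |z_p|\leq C_0\}$ has $\omega$-measure $3c_0>0$. For powers $C_1>C_0$ and $\gamma$ of $p$, put $|z|_*=\max(|z_p|/C_1,\,|z_p\wedge u|/\gamma)$ and
$$\cK=\{|z_\infty|<C_0,\ |z|_*\leq C_0/C_1\},\qquad\cK'=\{|z_\infty|\leq C_0,\ |z|_*\leq1\}.$$
Given $C_1$, choose $\gamma$ so small that $\omega(\cK')\leq2\nu(Y)+1$. As $\cK$ is open and $\cK'$ is compact, for large $N$ we have $\omega_N(\cK)\geq2c_0$ and $\omega_N(\cK')\leq2\nu(Y)+2$.

If $u_Nz_p\neq0$, then $z(t)=\exp(tu_N)z$ is a nonconstant polynomial in $t\in\QQ_p$ of degree at most $D=\dim V$. The set $\{t:|z(t)|_*\leq1\}$ is a finite disjoint union of maximal balls. By maximality and Lagrange interpolation, $\sup|z(t)|_*\gg1$ on each of them. A second application of interpolation gives
$$|\{t:z(t)\in\cK\}|\ll_{p,D}(C_0/C_1)^{1/D}\,|\{t:z(t)\in\cK'\}|.$$
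Integrating over orbits with respect to the invariant measure $\omega_N$, we obtain
$$\omega_N(\cK\cap\{u_Nz_p\neq0\})\ll_{p,D}(C_0/C_1)^{1/D}\omega_N(\cK').$$
Fix $C_1$ so large that the left side is at most $c_0$.

If $\mathfrak h_Nz_p\neq0$, the equation $u_Nhz_p=0$ defines a proper subvariety of $\SO(v_p^\perp)$, since the conjugates of $u_N$ span $\mathfrak h_N$. By invariance and Fubini's theorem, $\omega_N$-almost every $z$ with $u_Nz_p=0$ therefore has $\mathfrak h_Nz_p=0$. We conclude that
\begin{equation}\label{eq:fixed}
\omega_N(\cK\cap\{\mathfrak h_Nz_p=0\})\geq c_0\quad\text{for all large }N.
\end{equation}

\medskip\noindent Step 2: The algebraic consequence.

A point in the support of $\nu_N$ has the form $\Lambda w(x)g$, where $gv=x$ and $g$ lies in one of the sets $g_iK$ of Lemma \ref{l:mass}. Choose $y(x)\in W(\ZZ)$ at bounded real distance from $w(x)$. The representative $b=y(x)^{-1}w(x)g$ then lies in a fixed compact subset of $P_S$. So $\cV\cap b\cK$ lies in a fixed finite set. Moreover, $\Ad(b_p)\mathfrak h_N$ is the Lie algebra over $\QQ_p$ of $y(x)^{-1}\bG_x\,y(x)$.

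By \eqref{eq:fixed} and the pigeonhole principle, there is a single $z\in\cV$ such that, along a subsequence, $\gg|E_N|$ of these vectors $x$ satisfy
\begin{equation}\label{eq:incl}
y(x)^{-1}\bG_x\,y(x)\subset\bJ,
\end{equation}
where $\bJ$ is the stabilizer of $z$ in $\bP$. Two of them are not proportional. Since $\Lie\bG_x$ is a maximal subalgebra of $\Lie\bG$, the group $\bJ$ maps onto $\bG$.

Suppose $W\subset\bJ$. Then $\bJ=\bP$, so $\Lie\bL$ is an ideal, and over $\QQ_p$ it contains $u$. As $u$ acts nontrivially on every irreducible summand of $W$, this ideal contains $W$. This contradicts the choice of $\bL$.

So Lemma \ref{l:levi} applies, and $\pi(\bJ)=w_0\bG w_0^{-1}$. By \eqref{eq:incl}, the integral vector $\pi(y(x))+w_0$ is fixed by $\bG_x$. It therefore equals $\rho Z_d(x)$ with $\rho\in\QQ$. The vector $x$ is primitive in one of finitely many rational lattices, so $\rho$ has bounded denominator. On the other hand, $\pi(y(x))=\theta Z_d(x)+O(1)$ by \eqref{eq:proj}, and $|Z_d(x)|\asymp N^{d/2}$. Hence $|\theta-\rho|\ll N^{-d/2}$, although $\theta$ is $d$-minor. This contradiction proves case (a).
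\end{proof}

\subsection*{Three squares}
Now the stabilizer $T_i\subset\bG(\QQ_{p_i})$ of $v_{p_i}$ is a split torus that does not depend on $N$, and $\nu$ is invariant under $T=T_1\times T_2$. Let $G^+\subset G_S$ be the image of the spin group. It is open and normal of finite index, and $TG^+=G_S$. Let $a_i\in T_i\cap G^+$ have eigenvalues $p_i^2,1,p_i^{-2}$, and let $A=\langle a_1,a_2\rangle\cong\ZZ^2$. By strong approximation and the Mautner phenomenon, $A$ acts ergodically on each $G^+$-orbit in $X$. We use two deep results.

\begin{itemize}
\item \emph{Duke's theorem} \cite{Duke}, in the adelic form of \cite[Theorem 4.6]{ELMV}: any limit of homogeneous toral measures on $\bG(\QQ)\backslash\bG(\mathbb A)$ with discriminants tending to infinity is invariant under the image of the adelic spin group. By Witt's theorem, $\mu_N$ is a sum of boundedly many bounded multiples of such measures, of discriminant $\asymp N$, projected to level $q'$ and restricted to $X$. So the image $\mu$ of $\nu$ in $X$ is $G^+$-invariant.

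\item \emph{The theorem of Einsiedler and Lindenstrauss for perfect groups} \cite[Theorem 1.6]{EL}. Consider an $S$-arithmetic quotient of a perfect $\QQ$-group on which the subgroup generated by unipotent elements acts ergodically. Let $\ZZ^2$ act by a diagonalizable subgroup of class $\cA'$, whose projection to each $\QQ$-simple factor is proper. Then an invariant ergodic probability measure that projects to Haar measure on each $\QQ$-simple factor is algebraic.
\end{itemize}

The second result applies to the action of $A$ on each orbit of $W_S\rtimes G^+$ in $Y$. Indeed, $\bP$ is perfect, its only simple factor is $\bG$, and the ergodicity condition holds by strong approximation. The class $\cA'$ condition holds because $A$ is trivial at $\infty$ and its eigenvalues at $p_i$ are powers of $p_i$.

\begin{proof}[Proof in case (b)]
Almost every $A$-ergodic component of $\nu$ projects to the Haar measure on a $G^+$-orbit in $X$. It is therefore algebraic, with a group $\bL$ that maps onto $\bG$. We must show that the components with $W\not\subset\bL$ have total mass zero.

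\medskip\noindent Step 1: The exceptional components.

Take such a component, and let $\pi$ and $w_0$ be given by Lemma \ref{l:levi}. Put $\Lambda_d=W_d(\ZZ_S)\rtimes\Gamma$. Since $w_0\in\Lambda_d$, the image of the component under $\pi$ is carried by $\Lambda_dG_Sz$ for some $z\in W_d(\QQ_S)$.

If $z'\neq z$, the sets $\Lambda_dG_Sz$ and $\Lambda_dG_Sz'$ meet only over points $\Gamma g$ with $g(z'-z)\in W_d(\ZZ_S)$. These points form a Haar null set. So the $A$-invariance of the component implies that $A$ fixes $z$, that is, $z_{p_i}\in\QQ_{p_i}Z_d(v_{p_i}^*)$. Multiplying $\pi$ by an integer, we may replace $\QQ_{p_i}$ by $\ZZ_{p_i}$ here.

Thus the component is carried by one of countably many compact sets $\cB=\cB(\pi,C_0)$, with $C_0\in\mathbb N$. Here $\cB$ consists of the $y\in Y$ such that $\pi(y)\in\Lambda_dG_Sz$ for some $z$ with
$$|z_\infty|\leq C_0,\qquad z_{p_i}\in\ZZ_{p_i}Z_d(v_{p_i}^*)\quad(i=1,2).$$
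It remains to prove that $\nu(\cB)=0$.

The set $\cB$ is $T$-invariant. So the image of $\nu|_{\cB}$ in $X$ is $T$-invariant and is bounded by $\mu$. By the ergodicity of $A$ it is $G^+$-invariant, and hence $G_S$-invariant. It therefore equals $\nu(\cB)$ times the Haar probability measure on $X$.

\medskip\noindent Step 2: Concentration in one coordinate.

Write $p=p_1$ and $N^*=Q(v_p^*)\in\ZZ_p^\times$. Consider the zonal harmonic
$$h(x)=2^d|x|^dP_d(x_1/|x|)\in\cH_d,$$
which is a polynomial with integer coefficients in $x_1$ and $Q(x)$.

If $d$ is odd, put $t^*=0$. If $d$ is even, then $p\equiv1\pmod4$, so $N^*$ is a square. In this case put $t^*=\zeta\sqrt{N^*}$, where $\zeta\in\ZZ_p$ is a root of $P_d$. Since $P_d(\pm1)=\pm1$, we have $\zeta\not\equiv\pm1\pmod p$. In both cases $N^*-t^{*2}$ is a unit, and $h(x)=0$ whenever $Q(x)=N^*$ and $x_1=t^*$.

Let $M$ be a large power of $p$, and let $t$ be an integer congruent to $t^*$ modulo $M$. Put
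$$K_M=\{g\in K:\ (g_pv_p^*)_1\equiv t\pmod M\}.$$
Modulo $M$, the sphere $Q=N^*$ has $\asymp M^2$ points, and its section $x_1=t$ has $\asymp M$ points. So $K_M$ has Haar measure $\gg1/M$. The homomorphism
$$\lambda_M:\QQ_S\to\RR/\ZZ,\qquad\lambda_M(s)=s_\infty/M-\sum_{i=1}^2\{s_{p_i}/M\}_{p_i},$$
vanishes on $\ZZ_S$. For a constant $C_1$, we may therefore define the open set
$$O_M=\{\Lambda wg:\ g\in K_M,\ \|\lambda_M(\langle h,\pi(w)\rangle)\|<C_1/M\}.$$

Let $\Lambda wg\in\cB$ with $g\in K_M$. Then $\pi(w)\equiv gz$ modulo $W_d(\ZZ_S)$, with $z$ as in Step 1. The $p$-component of $\langle h,gz\rangle$ is a $\ZZ_p$-multiple of $h(g_pv_p^*)$, so it lies in $M\ZZ_p$. The $p_2$-component is integral, and the real component is $O(C_0)$. Hence, for a suitable $C_1$ independent of $M$, the point lies in $O_M$. By Step 1,
\begin{equation}\label{eq:lower}
\nu(O_M)\gg\nu(\cB)/M.
\end{equation}

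\medskip\noindent Step 3: The sieve bound.

For large $N$ we have $v_p\equiv v_p^*\pmod M$. So by \eqref{eq:unfold} and \eqref{eq:proj}, $\nu_N(O_M)$ is at most the proportion of $x\in E_N$ with
$$x_1\equiv t\pmod M,\qquad\|\theta h(x)/M\|<C_1/M.$$
On $E_N$, the function $\theta h(x)/M$ is a polynomial of degree $d$ in $x_1$ alone. Its leading coefficient $\binom{2d}d\theta/M$ is $d$-minor. Lemma \ref{l:nonconc} with $\varepsilon=C_1/M$ gives
$$\nu(O_M)\leq\liminf_{N\to\infty}\nu_N(O_M)\ll C_1/M^2.$$
Comparing with \eqref{eq:lower} and letting $M\to\infty$, we obtain $\nu(\cB)=0$. This proves case (b).
\end{proof}

\subsection*{The corollaries}
\begin{proof}[Proof of Corollary \ref{cor:weyl}]
Suppose that \eqref{eq:large} holds for some $\delta>0$ and infinitely many $N$. The difference of the two sides of \eqref{eq:dec} is divisible by $Q-N$. So the leading form of $f$ lies within $O(N^{-k/2})$ of $q^{-1}\ZZ[x]_k+Q\cdot\RR[x]_{k-2}$, where subscripts denote forms of the given degree. This set is closed, because the second summand is a rational subspace. As $q$ takes finitely many values, the leading form belongs to one of these sets, contrary to the hypothesis. The same argument applies to the nonzero integer multiples of $f$, and Weyl's criterion gives equidistribution.
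\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
(1) A positive integer $u$ has the form $\lfloor\alpha_ia\rfloor$ exactly when the fractional part of $u/\alpha_i$ exceeds $1-1/\alpha_i$. By Corollary \ref{cor:weyl} and Duke's theorem, the points $(x/\sqrt N,x_1/\alpha_1,x_2/\alpha_2,x_3/\alpha_3)$, $x\in E_N$, equidistribute in the product of the sphere with $(\RR/\ZZ)^3$. So for large $N$, some $x$ with positive coordinates satisfies all three conditions.

(2) Furstenberg's correspondence principle and the spectral theorem give a finite positive measure $\sigma$ on $(\RR/\ZZ)^3$ with $\sigma(\{0\})>0$, such that $\hat\sigma(x)=0$ unless $x\in A-A$. Choose $q$ so that the rational points $\xi$ with $q\xi\neq0$ have total mass less than $\sigma(\{0\})/2$. By Corollary \ref{cor:weyl} and dominated convergence,
$$\liminf_{N\to\infty}\ \operatorname{Re}\frac1{|E_N|}\sum_{x\in E_N}\hat\sigma(qx)\geq\frac{\sigma(\{0\})}2>0.$$
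Hence, for large $N$, we have $qx\in A-A$ for some $x\in E_N$.
\end{proof}

\end{document}
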